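# On doubling entire curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Green–Griffiths–Lang conjecture predicts that a surface of general type without rational or elliptic curves contains no entire curve. We prove this, on every surface of general type, for entire curves whose area measure is doubling. The proof rests on a second main theorem, with truncation one and in any dimension, for recurrent solutions of algebraic differential equations.

*Keywords:* complex hyperbolicity, entire curve, Green–Griffiths conjecture, second main theorem. *AMS classification:* 32Q45, 32H30, 14J29.

## 0. Introduction

Let $X$ be a complex projective manifold with a Hermitian metric. Brody's lemma [2] extracts an entire curve from a divergent sequence of holomorphic discs. Duval [5] showed that such a curve can be found wherever an Ahlfors current has mass, by doubling discs of the source while keeping their area bounded. McQuillan [15] had used these currents to attack the central problem of the subject:

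**Conjecture [6], [12].** *No entire curve is Zariski dense in a variety of general type. In particular, a surface of general type without rational or elliptic curves is hyperbolic.*

In the opposite direction, ampleness of the canonical bundle of a hyperbolic projective manifold was recently announced in [17] (see [9]). The conjecture itself is open already for surfaces.

McQuillan proved it when $c_1^2>c_2$ (see also [3]). On an arbitrary surface of general type, entire curves still satisfy an algebraic differential equation [6], so they lift to leaves of a foliation by curves on an auxiliary variety. But that variety may have any dimension, and McQuillan's analysis needs a resolution of the singularities of the foliation, which to my knowledge is available only up to dimension three [16]. Later progress has concerned special classes, such as generic surfaces in $\mathbf P^3$ (see [7] and its references).

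We treat all surfaces of general type, and restrict the curve instead. Areas are counted with multiplicity, and $2d$ is the disc concentric with $d$ of twice the radius.

**Definition.** An entire curve $f:\mathbf C\to X$ is *doubling* if there is a constant $C$ such that, for every disc $d\subset \mathbf C$,
$$\operatorname{area} f(2d)\le C\,(1+\operatorname{area} f(d)).$$

This does not depend on the metric. It holds for the *nondegenerate* Brody curves of [14], those with bounded derivative and no constant limit of translates. Indeed the area of such a curve on a large disc is comparable to the Euclidean area of the disc. In particular it holds for almost periodic curves.

**Theorem 1.** *Let $X$ be a surface of general type and $f$ a doubling entire curve in $X$. Then the closure of $f(\mathbf C)$ contains a rational or an elliptic curve.*

Here rational and elliptic curves are allowed to be singular.

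The theorem comes from a statement valid in any dimension. For an entire curve $f$ of area greater than $1$ and $a\in\mathbf C$, let $\rho_f(a)$ be the radius of the disc centred at $a$ on which $f$ has area $1$. The curve
$$f_a(z)=f(a+\rho_f(a)z)$$
is $f$ *recentred* at $a$. A *recurrent family* is a nonempty set $\mathcal H$ of entire curves, each of area $1$ on the unit disc, which is compact for locally uniform convergence, stable under recentring, and minimal for these properties. Its members have the same Zariski closure $Y$.

Such a curve is *differentially algebraic* if, along it, every rational function on $Y$ satisfies an algebraic differential equation with respect to a fixed nonconstant one. Projections of leaves of algebraic foliations by curves have this property, whatever the singularities of the foliation.

Write $D_R$ for the disc $|z|<R$. For $g\in\mathcal H$, let $A(R)$ and $L(R)$ be the area of $D_R$ and the length of its boundary in the metric $|dz|/\rho_g$. We shall see that $L(R)=o(A(R))$ along a sequence of radii.

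**Theorem 2.** *Let $\mathcal H$ be a recurrent family of differentially algebraic curves, with Zariski closure $Y$. Let $\hat Y\to Y$ be a projective resolution, $B$ a simple normal crossing divisor on $\hat Y$, and $Z$ a divisor linearly equivalent to $K_{\hat Y}+B$. Then every $g$ in a dense $G_\delta$ subset of $\mathcal H$, lifted to $\hat Y$, satisfies*
$$\sum_{z\in D_R}\operatorname{ord}_z g^*Z\ \le\ \#\{z\in D_R: g(z)\in B\}+O(L(R)).$$
*In particular $Y$ is not of general type.*

For this class of curves, this is the second main theorem with truncation one predicted by Griffiths and Vojta, in the unintegrated form of Ahlfors.

Here is the idea when $B=0$. The normal bundle of a leaf is flat, a fact also central to [15] and [3]. A canonical form therefore gives, along the curve, solutions of a linear differential equation. The logarithmic derivative of their Wronskian is an algebraic form $\beta$, and the zeros of the canonical form give it positive residues. Compactness of $\mathcal H$ provides short contours on which $\beta$ is under control, so the sum of its residues is negligible.

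The difficulty lies at the singularities of the foliation, where residues could have any sign. We do not resolve these singularities. By Baire's theorem we only need to consider passages through them which persist for all nearby curves of $\mathcal H$. Such passages belong to an algebraic family of formal arcs, and by recurrence they occur with positive density. An auxiliary polynomial, as in the method of Schneider and Lang ([11], and [1] for foliations), then forces this family to have the largest possible dimension. This gives the residue the right sign.

We note two consequences.

**Corollary.** *For a surface of general type, the following are equivalent: it contains a rational or an elliptic curve; it contains a nondegenerate Brody curve; it contains a doubling entire curve.*

Indeed a rational or elliptic curve is the image of a doubly periodic map. So in a counterexample to the second half of the conjecture, every Brody curve would be almost constant on arbitrarily large discs.

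**Corollary.** *A surface of general type with a Hermitian metric of nonpositive holomorphic sectional curvature is hyperbolic if and only if it contains no elliptic curve.*

For such a metric, $\log\|f'\|$ is subharmonic for every entire curve $f$. This excludes rational curves. It also shows that a Brody curve has constant speed, hence is doubling.

These results do not settle the conjecture. The exponential is not doubling, and Brody's lemma gives no lower bound on the area of the curve it produces. I do not know how to remove the hypothesis.

## 1. Preliminaries

We use two known results. The first is Gromov compactness (see [18], or [5, §1]).

**Theorem.** *Let $g_j:D_R\to X$ be holomorphic maps of bounded area. After extraction, either $g_j$ converges locally uniformly, or some rational curve consists of limits of points of the $g_j(D_R)$.*

The second is due to Green and Griffiths [6] for surfaces. The proof of its vanishing part was completed in [19], and [4] treats any dimension.

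**Theorem.** *If $X$ is of general type, there is a nonzero algebraic jet differential $P$, with values in a line bundle, such that $P(f)\equiv0$ for every entire curve $f$.*

In rational coordinates on $X$, such a $P$ is a polynomial in finitely many derivatives of the coordinates of $f$, with coefficients in $\mathbf C(X)$.

Now fix a recurrent family $\mathcal H$.

**Recurrence.** The functions $\rho_g$ are $1$-Lipschitz. Both $\rho_g(b)$ and $g_b$ depend continuously on $(g,b)$, and $(g_a)_b=g_{a+\rho_g(a)b}$. By minimality, a closed subset of $\mathcal H$ stable under recentring is empty or equal to $\mathcal H$. This is why all members have the same Zariski closure.

For the same reason, the recentrings of any member are dense in $\mathcal H$. Given a nonempty open set $U\subset\mathcal H$, finitely many of the open sets $\{g:g_b\in U\}$ therefore cover $\mathcal H$. Applying this to $g_a$, we get:

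(R) *There is $s$ such that, for all $g\in\mathcal H$ and $a\in\mathbf C$, the disc $D(a,s\rho_g(a))$ contains a point $a'$ with $g_{a'}\in U$.*

**Counting.** Fix $g\in\mathcal H$, write $\rho=\rho_g$, and call the discs $D(a,\rho(a))$ *cells*. By compactness of $\mathcal H$, for each $s$ the ratio $\rho(b)/\rho(a)$ is bounded above and below when $|b-a|\le s\rho(a)$. So cells are uniformly comparable to unit balls of the metric $|dz|/\rho$. In this paragraph lengths and areas refer to that metric, and $R$ is large.

Take a maximal set of points $a$ of $\partial D_R$ whose discs $D(a,\rho(a)/10)$ are disjoint. Each of these discs contains an arc of $\partial D_R$ of length bounded below, so there are $O(L(R))$ such points. Their cells cover $\partial D_R$. Hence, for fixed $s$, all discs $D(b,s\rho(b))$ meeting $\partial D_R$ lie in a set of area $O(L(R))$. Comparing areas gives:

(a) *A set with a bounded number of points in each cell has $O(A(R)+L(R))$ points in $D_R$.*

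(b) *A set meeting every disc $D(a,s\rho(a))$ has at least $cA(R)-O(L(R))$ points in $D_R$, where $c>0$ depends only on $s$.*

For (a), cover $D_R$ by cells in the same way. For (b), note that discs $D(p,s'\rho(p))$ centred on the set cover $\mathbf C$ for some $s'$, and have bounded area.

Since $\rho(z)\le\rho(0)+|z|$, the area $A(R)$ tends to infinity. By Cauchy–Schwarz, $L(R)^2\le2\pi R\,A'(R)$. If $L\ge\varepsilon A$ for all large $R$, then $(-1/A)'\ge\varepsilon^2/(2\pi R)$, which is absurd. So, as in Ahlfors' lemma, there are radii $R_j\to\infty$ with
$$L(R_j)=o(A(R_j)).\tag{1}$$

**The differential field.** Fix a nonconstant $x\in\mathbf C(Y)$. Along $g\in\mathcal H$, rational functions on $Y$ become meromorphic functions on $\mathbf C$, on which $\partial=d/dx$ acts. Together with their successive derivatives they generate a field.

The polynomial relations among these generators do not depend on $g$, because the set of curves satisfying a given relation is closed and stable under recentring. We obtain a single differential field $(K,\partial)$ containing $\mathbf C(Y)$, with an embedding $h\mapsto h_g$ into the meromorphic functions for each $g\in\mathcal H$. These embeddings commute with recentring. We often drop the index $g$.

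They are also continuous in the following sense. Let $h\ne0$, $g_0\in\mathcal H$ and $z_0\in\mathbf C$. Near $z_0$, and for $g$ near $g_0$, the function $h_g$ is a quotient of two holomorphic functions which depend continuously on $g$ and do not vanish identically. This holds for $h\in\mathbf C(Y)$, and is preserved by the field operations and by $\partial$. It also holds for $dx/dz$.

The curves are differentially algebraic exactly when $K$ has finite transcendence degree over $\mathbf C$.

**Contours.** Compactness gives control on suitable contours.

**Lemma 1.** *Let $g\in\mathcal H$.*

i) *For $h\in K^*$, the number of zeros and poles of $h$ in $D(a,2\rho(a))$, with multiplicity, is bounded independently of $a$. The same holds for $dx$.*

ii) *Let $\eta_1,\dots,\eta_r$ be forms of the type $h\,dx$ with $h\in K$, or $d\log(dx/dz)$. For large $R$ there is a set $\Omega_R$, the union of $D_R$ and of $O(L(R))$ discs $D(a,r_a)$ with $r_a<2\rho(a)$, such that for each $i$*
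$$\sum_{z\in\Omega_R}\operatorname{Res}_z\eta_i=O(L(R)).$$

*Proof.* Let $g_0\in\mathcal H$. By continuity and Hurwitz's theorem, the numbers of zeros and poles in $D_2$ are bounded for all curves near $g_0$. Choose a circle $|z|=r$, with $1<r<2$, avoiding the zeros of the local numerators and denominators attached to $g_0$. For all curves near $g_0$, the $\eta_i$ are then holomorphic and uniformly bounded on this circle.

Cover $\mathcal H$ by finitely many such neighbourhoods and apply these bounds to $g_a$. This proves i). It also gives, for each $a$, a radius $r_a\in(\rho(a),2\rho(a))$ such that $\int|\eta_i|$ over $\partial D(a,r_a)$ is uniformly bounded.

Add to $D_R$ the $O(L(R))$ discs $D(a,r_a)$ corresponding to cells that cover $\partial D_R$. The boundary of the union consists of arcs of the small circles. The residue theorem gives ii). $\square$

Apply ii) to $dh/h=(\partial h/h)\,dx$ and use i) on the small discs. We get, for $h\in K^*$,
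$$\sum_{z\in D_R}\operatorname{ord}_zh=O(L(R)).\tag{2}$$

## 2. Proof of the theorems, global part

We work in the setting of Theorem 2. Let $n=\dim Y$, and let $m+1$ be the transcendence degree of $K$ over $\mathbf C$.

By the differential primitive element theorem [10, II.8], there is a nonzero $y\in K$ which generates $K$ as a differential field over $\mathbf C(x)$. The $m+1$ elements $x,y,\dots,\partial^{m-1}y$ are then algebraically independent. There is also a polynomial equation
$$\Phi(x,y,\partial y,\dots,\partial^my)=0$$
whose *separant* $S$, the derivative of $\Phi$ in its last variable, is nonzero in $K$.

**The linear equation.** The space $\Omega_{K/\mathbf C(x)}$ of differentials modulo $dx$ has dimension $m$ over $K$. It carries the operator
$$\nabla(h_1\,dh_2)=\partial h_1\,dh_2+h_1\,d(\partial h_2),$$
which extends to exterior powers by the Leibniz rule.

Write $Z$ as the divisor of a rational $n$-form $\Theta$, viewed as a section of $K_{\hat Y}+B$. Then $\Theta=dx\wedge\omega$, where $\omega$ defines a nonzero element of $\Lambda^{n-1}\Omega_{K/\mathbf C(x)}$. Let $q\ge1$ be the smallest integer for which there is a relation
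$$\nabla^q\omega=a_1\nabla^{q-1}\omega+\dots+a_q\omega,\qquad a_i\in K.$$
Put $\beta=a_1\,dx$. We shall prove the following in §3.

**Proposition.** *For $g$ in a dense $G_\delta$ subset of $\mathcal H$ and every $z\in\mathbf C$, the residue of $\beta$ at $z$ is an integer, and*
$$\operatorname{Res}_z\beta\ \ge\ q\,\bigl(\operatorname{ord}_zg^*Z-\mathbf 1_B(g(z))\bigr)-\frac{q(q+1)}2\operatorname{ord}_z dx.\tag{3}$$

All the terms of (3) are governed by finitely many functions. Cover $\hat Y$ by finitely many affine open sets $Y_\alpha$ on which $B$ is principal and $K_{\hat Y}+B$ has a generator $\Theta_\alpha$. Let $\mathcal E\subset K^*$ be the finite set consisting of:

- $x$, $y$, $S$, and $a_1$ if it is nonzero;
- for each $\alpha$, generators of the ring of $Y_\alpha$, an equation of $B$ on $Y_\alpha$, and $\Theta/\Theta_\alpha$.

The point $g(z)$ lies in $Y_\alpha$ exactly when the generators of its ring have nonnegative order at $z$. So the orders at $z$ of the elements of $\mathcal E$ determine $\operatorname{ord}_zg^*Z$ and $\mathbf 1_B(g(z))$. Both numbers are bounded in modulus by the sum of the moduli of these orders.

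**Proof of Theorem 2.** Take $g$ as in the proposition. Apply Lemma 1 to $\beta$ and $d\log(dx/dz)$, and sum (3) over $\Omega_R$. The sums of $\operatorname{Res}_z\beta$ and of $\operatorname{ord}_zdx$ are both $O(L(R))$. Hence
$$\sum_{z\in\Omega_R}\bigl(\operatorname{ord}_zg^*Z-\mathbf 1_B(g(z))\bigr)\le O(L(R)).$$
By Lemma 1 i), applied to $\mathcal E$, replacing $\Omega_R$ by $D_R$ changes the left side by $O(L(R))$. This is the stated inequality.

Suppose now that $Y$ is of general type, and take $B=0$. Let $H$ be a hyperplane section of $X$ through $g(0)$ not containing $Y$, and denote its pullback to $\hat Y$ by $H$ as well. Since $K_{\hat Y}$ is big, there are $l\ge1$, an effective divisor $E$ and $h\in\mathbf C(Y)^*$ with
$$lZ=H+E+\operatorname{div}h.$$
By (2) and the inequality just proved, $g$ meets $H$ only $O(L(R))$ times on $D_R$.

On the other hand, every curve of $\mathcal H$ near $g$ meets $H$ on the unit disc, by Hurwitz's theorem. By (R) and (b), $g$ meets $H$ at least $cA(R)-O(L(R))$ times on $D_R$. This contradicts (1). $\square$

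**Proof of Theorem 1.** Assume that the closure of $f(\mathbf C)$ contains no rational curve. Then $f$ has infinite area, since otherwise it would extend to $\mathbf P^1$.

By the doubling property, the curves $f_a$ have uniformly bounded area on each $D_R$. No rational curve can appear in the limit, so they form a normal family. Its closure is compact and stable under recentring. By Zorn's lemma it contains a recurrent family $\mathcal H$, whose members lie in the closure of $f(\mathbf C)$.

Suppose that $g\in\mathcal H$ is Zariski dense. Choose algebraically independent $x,u\in\mathbf C(X)$. The jet differential $P$ of §1 is a nonzero polynomial over $\mathbf C(X)$ in $x',\dots,x^{(l)},u',\dots,u^{(l)}$, for some $l$.

By the chain rule, rewrite $P$ as a polynomial in $x',\dots,x^{(l)}$ and $\partial u,\dots,\partial^lu$. It is still nonzero, since this substitution is invertible where $x'\ne0$.

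Now $P$ vanishes on $g\circ\varphi$ for every nonconstant polynomial $\varphi$. At a general point of the curve, varying $\varphi$ gives $x',\dots,x^{(l)}$ arbitrary values with $x'\neq 0$, and leaves the $\partial^ju$ unchanged. So each coefficient of $P$ with respect to $x',\dots,x^{(l)}$ vanishes along $g$. One of these is a nontrivial relation over $\mathbf C(X)$ among $\partial u,\dots,\partial^lu$. As $\mathbf C(X)$ is algebraic over $\mathbf C(x,u)$, the field $K$ has finite transcendence degree. This contradicts Theorem 2.

Therefore $Y$ is a curve. Its normalization receives a nonconstant map from $\mathbf C$, so $Y$ is rational or elliptic, and $g(\mathbf C)$ is dense in it. $\square$

## 3. Proof of the theorems, local part

It remains to prove the proposition. At a point where all elements of $\mathcal E$ have order zero, $\beta$ and $dx$ are holomorphic and the bracket in (3) vanishes, so (3) holds. We deal with the other points.

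**Persistent points.** Let $\Sigma_g\subset\mathbf C$ be the set of zeros and poles, along $g$, of $dx$ and of the elements of $\mathcal E$. For an integer $R$, the cardinality of $\Sigma_g\cap D_R$ is locally bounded as a function of $g$. By the argument principle it is lower semicontinuous. Hence it is locally constant on a dense open set $G_R\subset\mathcal H$. We prove the proposition for $g_0\in\bigcap_RG_R$.

Let $z_0\in\Sigma_{g_0}$ be a point where some element of $\mathcal E$ has nonzero order. For $g$ in a neighbourhood $U$ of $g_0$, a small disc around $z_0$ contains exactly one point $z(g)$ of $\Sigma_g$, and this point depends continuously on $g$. By the argument principle, the orders at $z(g)$ of $dx$ and of the elements of $\mathcal E$ are constant on $U$.

So the right side of (3) at $z(g)$ is constant on $U$. The left side is a contour integral, hence continuous in $g$. It is therefore enough to find, in every nonempty open subset of $U$, one curve for which the residue is an integer satisfying (3). In particular we may replace $U$ by nonempty open subsets as often as we like.

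Let $k-1$ be the order of $dx$ at $z(g)$. Choose a local coordinate $t$ centred at $z(g)$, continuously in $g$, such that
$$x=x_0+t^k,$$
with $x_0=0$ if $k<0$. Then $y$ is a Laurent series in $t$ of constant order. Its coefficients, like $x_0$, depend continuously on $g$.

**The recursion.** We show that finitely many coefficients determine this series. The argument goes back to Hurwitz [8], and the estimate of the denominators is of the kind found in [13].

Put $\theta=t\,d/dt$, so that $\partial=k^{-1}t^{-k}\theta$. The equation $\Phi=0$ becomes
$$\Psi(y,\theta y,\dots,\theta^my)=0,$$
where $\Psi$ is a polynomial with coefficients in $\mathbf C[x_0,t,t^{-1}]$. Let $\Psi_0,\dots,\Psi_m$ be its partial derivatives, evaluated along the series $y$. Then $\Psi_m=(k^{-1}t^{-k})^mS$ has finite and constant order.

Let $s$ be the least order of the $\Psi_i$, and let
$$Q(\lambda)=\sum_i(\text{coefficient of }t^s\text{ in }\Psi_i)\,\lambda^i\neq 0.$$
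After shrinking $U$, both $s$ and $\deg Q$ are constant, and the roots of $Q$ are bounded.

Fix a large integer $n_0$, greater than the moduli of these roots. Write $y=p+t^{n_0}w$, where $p$ collects the terms of degree at most $n_0$ and $w=\sum_{j\ge1}w_jt^j$. Let $\xi_g$ be the finite vector formed by $x_0$ and the coefficients of $p$.

Expand $\Psi$ at $p$ by Taylor's formula. If $n_0$ is large enough:

- the part linear in $w$ is $t^{n_0+s}Q(\theta+n_0)w$, plus terms whose coefficients are divisible by $t^{n_0+s+1}$;
- the coefficients of the nonlinear part are divisible by $t^{n_0+s+1}$, since they contain the factor $t^{2n_0}$ and the remaining factors have poles of order bounded independently of $n_0$.

Since the total is zero, the term independent of $w$ is also divisible by $t^{n_0+s+1}$. We obtain
$$Q(\theta+n_0)\,w=t\,F(t,w,\theta w,\dots,\theta^mw),$$
where $F$ is a polynomial. The coefficients of $Q$ and $F$ are polynomials in $\xi=\xi_g$.

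Put $Q_j=Q(n_0+j)$, which does not vanish at any $\xi_g$ for $j\ge1$. Comparing coefficients of $t^j$ gives
$$Q_j\,w_j=\text{a linear combination of products }w_{j_1}\cdots w_{j_r}\text{ with }j_1+\dots+j_r<j.\tag{4}$$
The empty product is allowed. The coefficients in (4) and the $Q_j$ are polynomials in $\xi$ whose degrees are bounded by some $b\ge1$ independent of $j$.

Set
$$\Delta_j=\prod_{i\le j}Q_i^{\lfloor j/i\rfloor},\qquad \sigma(j)=\sum_{i\le j}\lfloor j/i\rfloor=O(j\log j).$$
If $j_1+\dots+j_r\le j$, then $\Delta_{j_1}\cdots\Delta_{j_r}$ divides $\Delta_j$, and the quotient is a product of $\sigma(j)-\sum\sigma(j_i)$ factors $Q_i$. If the inequality is strict, $Q_j$ is one of these factors. By induction, (4) gives:
$$\Delta_jw_j\ \text{is a polynomial in }\xi\text{ of degree at most }b\,\sigma(j).\tag{5}$$

**The generic arc.** Shrink $U$ so that the Zariski closure $V$ of $\{\xi_g:g\in U\}$ is minimal. Then every nonempty open subset of $U$ has Zariski dense image in $V$. Also $V$ is irreducible, because in a finite closed cover of $U$ one of the sets has interior.

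Let $\kappa=\mathbf C(V)$. The recursion (4), performed in $\kappa$, defines a series in $\kappa((t))$ which specializes to $y_g$ at each $\xi_g$. A polynomial in $x,y,\partial y,\dots$ vanishes on this generic series if and only if it vanishes along all $g\in U$, that is, if and only if it is zero in $K$. So we have an embedding of differential fields
$$K\subset\kappa((t)),\qquad x=x_0+t^k.$$

For each $h\in K^*$, the series of $h$ specializes to that of $h_g$, with the same order, whenever $\xi_g$ avoids a certain proper subvariety of $V$. In particular the elements of $\mathcal E$ have the same orders in $\kappa((t))$ as at the points $z(g)$. It now suffices to show that the residue of $\beta$ in $\kappa((t))$ is an integer satisfying (3).

**Counting parameters.** This is where recurrence is used.

**Lemma 2.** *We have $\dim V\ge m$.*

*Proof.* Suppose that $\dim V\le m-1$. Fix $\varepsilon\in(0,1)$, a large integer $M$, and $d=\lfloor\varepsilon M\rfloor$. Consider the polynomials $P$ of degree at most $d$ in the $m+1$ independent elements $x,y,\dots,\partial^{m-1}y$. They form a space of dimension at least $d^{m+1}/(m+1)!$.

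Choose an integer $c_0$ so large that, for each $v$ among $1,x,y,\dots,\partial^{m-1}y$, the series $t^{c_0}v$ is a power series whose $j$-th coefficient is one of the following: a polynomial in $\xi$ of degree at most one, or a constant multiple of some $w_i$ with $i\le j$. By (5), the $j$-th coefficient of $t^{c_0d}P$, multiplied by $\Delta_j$, is a polynomial in $\xi$ of degree at most $b(\sigma(j)+d)$.

To obtain $\operatorname{ord}_tP\ge M$, we ask that these polynomials vanish on $V$ for $j<M+c_0d$. There are $O(M)$ of them, each of degree $O(M\log M)$. The number of linear conditions on $P$ is thus
$$O\bigl(M\,(M\log M)^{\dim V}\bigr)=o(M^{m+1}).$$
For large $M$ there is a solution $P$, which is nonzero in $K$. Since no $\Delta_j$ vanishes at any $\xi_g$, the function $P_g$ vanishes to order at least $M$ at $z(g)$ for every $g\in U$.

Now fix one curve of $\mathcal H$. By (R) and (b), along this curve $P$ has at least $M\bigl(cA(R)-O(L(R))\bigr)$ zeros in $D_R$. By Lemma 1 i) and (a), it has at most $Cd\,(A(R)+L(R))$ poles there. The constants $c>0$ and $C$ do not depend on $\varepsilon$ or $M$.

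By (2), the numbers of zeros and poles differ by $O(L(R))$. Letting $R$ run through the radii of (1), we get $cM\le Cd\le C\varepsilon M$. This is false for small $\varepsilon$. $\square$

**The variations of the arc.** Let $\delta$ be a $\mathbf C$-derivation of $\kappa$. It acts on $\kappa((t))$ coefficient by coefficient, and commutes with $d/dx$. The derivation
$$\tilde\delta=\delta-\delta(x_0)\frac d{dx}:K\to\kappa((t))$$
kills $x$ and commutes with $d/dx$. It is thus a linear form on $\Omega_{K/\mathbf C(x)}$, and it is *horizontal*:
$$\frac d{dx}\langle\eta,\tilde\delta\rangle=\langle\nabla\eta,\tilde\delta\rangle .$$

The $\kappa$-linear map $\delta\mapsto\tilde\delta$ is injective. Indeed, suppose $\tilde\delta=0$ on $K$.

If $\delta(x_0)\ne0$, then $k>0$. Take $h\in\mathcal E$ of nonzero order. Then $\delta h$ has order at least $\operatorname{ord}h$, whereas $dh/dx$ has order $\operatorname{ord}h-k$. This contradicts $\tilde\delta h=0$.

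So $\delta(x_0)=0$, and $\delta$ kills all the coefficients of $y$. These, together with $x_0$, generate $\kappa$. Hence $\delta=0$.

By Lemma 2 there are $m$ derivations $\delta_1,\dots,\delta_m$ of $\kappa$ which are independent over $\kappa$. Horizontal forms that are independent over the constants $\kappa$ are independent over $\kappa((t))$. So the $\tilde\delta_i$ form a horizontal basis of the dual of $\Omega_{K/\mathbf C(x)}\otimes\kappa((t))$.

**End of the argument.** For $I=(i_1<\dots<i_{n-1})$, put
$$u_I=\omega(\tilde\delta_{i_1},\dots,\tilde\delta_{i_{n-1}})\in\kappa((t)).$$
These are the coordinates of $\omega$ in a horizontal basis. Hence the coordinates of $\nabla^j\omega$ are the $d^ju_I/dx^j$, and each $u_I$ solves
$$\frac{d^qu}{dx^q}=a_1\frac{d^{q-1}u}{dx^{q-1}}+\dots+a_qu.$$

Since $\omega,\dots,\nabla^{q-1}\omega$ are independent, some $q$ of the $u_I$ have a nonzero Wronskian $W_x$ with respect to $x$. By Abel's formula, $dW_x/W_x=\beta$. Thus
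$$\operatorname{Res}\beta=\operatorname{ord}W_x,$$
which is an integer. It remains to bound it from below.

Each $\delta_i-\tilde\delta_i$ is proportional to $d/dt$, and $\Theta=dx\wedge\omega$. Therefore
$$\Theta\Bigl(\frac d{dt},\delta_{i_1},\dots,\delta_{i_{n-1}}\Bigr)=\frac{dx}{dt}\,u_I.$$

Choose a chart $Y_\alpha$ containing the points $g(z(g))$. Its ring maps into $\kappa[[t]]$, so the generic arc is an arc in $Y_\alpha$. Near the centre of this arc, $\Theta_\alpha$ is a combination, with regular coefficients, of wedge products of forms $dv$ and $dv/v$. Here $v$ is regular in the first case, and is a local equation of a branch of $B$ in the second.

The $\delta_i$ never lower the order of a series, so they take values in $\kappa[[t]]$ on all these forms. The derivation $d/dt$ produces at most a simple pole, and only if the centre lies on $B$. Since $\Theta/\Theta_\alpha$ has order $\operatorname{ord}g^*Z$, we get
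$$\operatorname{ord}u_I\ \ge\ \mu:=\operatorname{ord}g^*Z-\mathbf 1_B-\operatorname{ord}dx .$$

Let $W_t$ be the Wronskian of the same $q$ series with respect to $t$. Factoring $t^\mu$ out of each of them gives $\operatorname{ord}W_t\ge q\mu$. Finally $W_t=(dx/dt)^{q(q-1)/2}\,W_x$, so
$$\operatorname{Res}\beta\ \ge\ q\mu-\frac{q(q-1)}2\operatorname{ord}dx
= q\,\bigl(\operatorname{ord}g^*Z-\mathbf 1_B\bigr)-\frac{q(q+1)}2\operatorname{ord}dx .$$
This is (3). The proposition, and with it both theorems, is proved. $\square$
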